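# The sharp metastable lifetime of short- and long-range Ising models in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact exponential rate of the lifetime of the metastable minus phase for Ising Glauber dynamics on $\mathbb Z^d$, at any fixed subcritical temperature, as the external field vanishes. For nearest-neighbour interactions this proves the Schonmann–Shlosman formula in dimensions $d\ge3$, where the lower bound was open. We also prove the formula for isotropic and axial power-law interactions in the fractional-perimeter regime. There the constant is an explicit function of the temperature and the spontaneous magnetization.

## 1. Introduction

Consider spins $\sigma_x=\pm1$ on $\mathbb Z^d$ with formal Hamiltonian
$$H=-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y-h\sum_x\sigma_x,\qquad J_{xy}=J(x-y),\quad J(0)=0 .$$
We treat three models.

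- **(NN)** $J(z)=\mathbf 1_{|z|=1}$, with $d\ge2$. Here we set $s=1$.
- **(ISO)** $J(z)=|z|^{-d-s}$, with $d\ge1$ and $0<s<1$.
- **(AX)** $J(z)=|z|^{-1-s}$ on the coordinate axes and $0$ elsewhere, with $d\ge1$ and $0<s<1$.

For $d=2$, (AX) is the bi-axial model of Jacquier, Spitoni and Ruszel [16], with their exponent $\lambda=1+s$.

The spin at $x$ flips at rate $\varphi(\beta\Delta_xH)$, where $\Delta_xH$ is the energy change. We allow $\varphi(r)=(1+e^r)^{-1}$ (heat bath) or $\varphi(r)=e^{-r_+}$ (Metropolis).

Fix $\beta>\beta_c$. Let $\mu^\pm$ be the pure phases at $h=0$, and let $m=\mu^+(\sigma_0)>0$. We define a shape $W$ of unit volume, centred at the origin, and its cost $w$.

For (NN), $W$ is the Wulff shape, and $w$ is the integral over $\partial W$ of the surface tension, with the factor $\beta$ included.

For (ISO), $W$ is a ball. For (AX), it is an axis-parallel cube. In both cases
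$$w=2\beta m^2\operatorname{Per}(W),\qquad \operatorname{Per}(E)=\int|E\setminus(E+z)|\,j(dz).$$
Here $j(dz)=|z|^{-d-s}dz$ for (ISO). For (AX), $j$ is the measure $|r|^{-1-s}dr$ on each axis, and $\operatorname{Per}(W)=2d/(s(1-s))$.

Put $\theta=1-s/d$ and $c=2\beta m$. The droplet free energy, its maximizer and its maximum are
$$F(v)=wv^\theta-cv,\qquad v_c=\Big(\frac{\theta w}{c}\Big)^{d/s},\qquad \Gamma=F(v_c)=\frac{s}{d-s}\,c\,v_c .$$

**Theorem 1.** *Consider (NN), (ISO) or (AX) at any $\beta>\beta_c$. Let $h\downarrow0$ and $t=\exp(\alpha h^{-(d-s)/s})$.*

1. *Let $0<\alpha<\Gamma/(d+1)$ and fix $\rho>0$. If the initial law is stochastically below the minus Gibbs state $\mu_{-\rho h}$ at field $-\rho h$, then the law of $\sigma_t$ converges weakly to $\mu^-$.*
2. *Let $\alpha>\Gamma/(d+1)$. For any initial law, the law of $\sigma_t$ converges weakly to $\mu^+$.*

Part 1 covers the all-minus start, and also the reversal of the field from $-h$ to $h$. For the bi-axial model the threshold is
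$$\frac\Gamma3=\frac{2\beta m s}{3(2-s)}\left(\frac{2(2-s)m}{s(1-s)}\right)^{2/s}.$$

### Previous results

For (NN), Aizenman and Lebowitz [1] predicted the time scale. Schonmann [23] proved it at low temperature, with non-matching constants. Schonmann and Shlosman [24] proved the sharp constant for $d=2$, using planar duality.

For $d\ge3$, Bodineau, Graham and Wouts [5] proved part 2 for $\beta$ above a threshold defined by slab percolation and spatial mixing. They left the matching lower bound open. The different regime of fixed $h$ and $\beta\to\infty$ was solved by Cerf and Manzo [8].

For power-law interactions, metastability was known for $d=1$, in finite volume, as $\beta\to\infty$ [11]. Phase separation was known for $d=1$ at low temperature, for a range of exponents [6]. The paper [16] studies the zero-temperature bi-axial isoperimetric problem as a first step towards metastability. It notes that no rigorous metastability result is known for a two-dimensional long-range Ising model.

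### What is new

To my knowledge, the following are new:

- part 1 for (NN) in $d\ge3$, at any temperature, and hence the existence and value of the sharp threshold;
- both parts for (ISO) and (AX);
- the equilibrium droplet estimates for (ISO) and (AX) at all $\beta>\beta_c$ (Theorem 3).

We do not treat the initial law $\mu^-$ itself or expansions in powers of $h$, both of which [24] obtains in the plane. We also do not treat power laws with $s\ge1$. For $s>1$, Theorem 2 applied with exponent $1$ reduces the problem to the equilibrium Wulff construction.

## 2. The equilibrium input

Set
$$L=h^{-1/s},\qquad a=L^{d-s}=hL^d,$$
$$\Lambda_K=[-KL,KL]^d\cap\mathbb Z^d,\qquad B_v=(v^{1/d}LW)\cap\mathbb Z^d,\qquad B_0=\emptyset .$$
The rescaled volume of plus phase in a finite set $B$ is
$$V_B=\frac1{2mL^d}\sum_{x\in B}(\sigma_x+m).$$
A field $h$ on $B$ multiplies Gibbs weights by $e^{acV_B}$, up to a constant.

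Write $\mu_A^\xi$ for the zero-field measure in $A$ with boundary condition $\xi$, and $\preceq$ for stochastic order. The notation $o(\cdot)$ refers to $L\to\infty$ with all other parameters fixed.

**Theorem 2.** *Let $J\ge0$ be even, and let $m>0$, $0<s\le1$ and $s<d$. Let $w>0$, and let $W$ be a convex body of unit volume with $0$ in its interior. Assume:*

- **(J)** $\sum_zJ(z)\min(|z|/r,1)\le Cr^{-s}$ *for all $r\ge1$.*
- **(W1)** *For all $K,v>0$,* $\ \mu^-_{\Lambda_K}(V_{\Lambda_K}\ge v)\le e^{-a(wv^\theta-o(1))}$.
- **(W2)** *For all $v,\tau>0$, if $K$ and then $L$ are large,* $\ \mu^-_{\Lambda_K}(V_{B_v}\ge v-\tau)\ge e^{-a(wv^\theta+\tau)}$.

*Then both conclusions of Theorem 1 hold.*

All three models satisfy (J).

For (NN) we use the following known theorem. Under $\mu^-_{\Lambda_K}$, the rescaled magnetization profile satisfies a large deviation principle at speed $L^{d-1}$. The rate of the profile $m(2\cdot\mathbf 1_E-1)$ is the integral of the surface tension over the reduced boundary of $E$ in $\mathbb R^d$. Other profiles have infinite rate. See [2, 9], and [7] for an account including $d=2$. The theorem holds for all $\beta>\beta_c$ by [3, 4].

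Its upper bound and Wulff's isoperimetric inequality give (W1). Its lower bound at $E=v^{1/d}W$ gives (W2). Theorem 1 therefore follows from Theorem 2 and the next result, proved in Section 6.

**Theorem 3.** *(ISO) and (AX) satisfy (W1) and (W2) for every $\beta>\beta_c$.*

### Preliminaries

We use the FKG, Holley and Griffiths inequalities freely. All dynamics are built from two rate-one Poisson clocks per site, with uniform marks. One clock attempts to set the spin to $+$ and the other to $-$. This coupling is monotone in the configuration, the field and the boundary condition.

Comparison with the dynamics in fixed finite cubes shows that every limit point of the law of $\sigma_t$ lies between $\mu^-$ and $\mu^+$. By monotonicity and translation invariance, Theorem 2 thus reduces to
$$\limsup\mathbb E_{\mu_{-\rho h}}\sigma_t(0)\le-m\quad\text{in part 1},\qquad \liminf\mathbb E_{-}\sigma_t(0)\ge m\quad\text{in part 2}.\tag{1}$$

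A *centred box* is a set $A\subset\mathbb Z^d$ lying between the lattice cubes $[-n,n]^d$ and $[-n-1,n+1]^d$ for some $n\ge-1$. A *box* is a centred box or any lattice cube. All boxes have diameter $O(L)$.

For a cube $R$ of side $\ell$, the numbers $\mu_R^+(\sigma_x)-m$ are nonnegative. Their average over $x\in R$, denoted $\varepsilon_\ell$, tends to $0$ as $\ell\to\infty$.

**Lemma 4.** *For $\varepsilon>0$ there is $c_0>0$ such that, for large $L$, every box $A$, every $B\subset A$ and every $\xi$,*
$$\mu_A^\xi\big(-\varepsilon\le V_B\le |B|L^{-d}+\varepsilon\big)\ge1-e^{-c_0L^d}.$$

*Proof.* Fix $\ell$ large. Tile all but $O(L^{d-1})$ sites of $A$ by $\ell$-cubes $R\subset A$. Given the spins in earlier cubes, the law in $R$ lies between $\mu_R^-$ and $\mu_R^+$. Apply Hoeffding's inequality to the two resulting product measures. ∎

Since $a=o(L^d)$, these exceptional events stay negligible after any tilt of size $e^{O(a)}$. By Lemma 4, $V_D\le V_{\Lambda_K}+\varepsilon$ outside such an event, for any given $D\subset\Lambda_K$. Hence (W1) gives
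$$\mu^-_{\Lambda_K}\big(e^{aw(V_D)_+^\theta}\big)\le e^{o(a)}.\tag{2}$$
By monotonicity, (W1) also holds for $\mu_A^-(V_A\ge v)$, uniformly over boxes $A\subset\Lambda_K$.

## 3. The minus phase survives until the threshold

We build a stationary process that lies above the true one until a critical droplet appears. In place of the hard restrictions on contours used in [23, 24], we use a Lipschitz penalty on the magnetization.

### 3.1 A penalized Gibbs measure

Fix $\kappa$ with $(d+1)\alpha<\kappa v_c<\Gamma$. Fix an integer $k\ge2$ with
$$c':=c(1+\rho)(1-1/k)^d>c.$$
Choose $\gamma>0$ with $c+\gamma\le c'$ and $c+\kappa+\gamma\le wv_c^{\theta-1}$. Then for $u\ge0$,
$$(c+\gamma)u+\kappa\min(u,v_c)-c'(u-v_c)_+\le(c+\kappa+\gamma)\min(u,v_c)\le wu^\theta.\tag{3}$$

Let $\bar H$ have couplings $\bar J=J\mathbf 1_{|z|\le L^2}$ and field $h+\sum_{|z|>L^2}J(z)$. This change can only raise the local field at a site. By (J), it raises it by $o(h)$.

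Let $n=\lceil KL\rceil$, and let $\mathcal Q$ be the family of cubes $nx+\{0,\dots,kn-1\}^d$, $x\in\mathbb Z^d$. Let $\pi$ be any Gibbs measure for the finite-range energy
$$\beta\bar H+a\,c(1+\rho)k^{-d}\sum_{Q\in\mathcal Q}(V_Q-v_c)_+ .\tag{4}$$

**Proposition 5.** *We have $\pi\succeq\mu_{-\rho h}$. If $K$ is a large enough constant, then uniformly in $Q\in\mathcal Q$,*
$$\pi(V_Q)\le o(1),\qquad \pi\big(e^{\kappa a\min(V_Q,v_c)}\big)\le e^{o(a)}.$$

*Proof.* For $Q_0\in\mathcal Q$ and $\kappa'\in[0,\kappa]$, let $\nu$ be the probability measure proportional to $e^{\kappa'a\min(V_{Q_0},v_c)}\pi$. We show that
$$\sup_Q\nu(V_Q)\le o(1),\quad\text{uniformly in }Q_0,\kappa'.\tag{5}$$
This gives both bounds, because the $\kappa'$-derivative of $\log\pi(e^{\kappa'a\min(V_{Q_0},v_c)})$ is at most $a\nu(V_{Q_0})$.

The proof of (5) is a contraction argument in the spirit of Dobrushin and Shlosman. Constants $C$ in this proof do not depend on $K$.

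*Step 1: coupling with the minus phase.* Each site lies in $k^d$ cubes of $\mathcal Q$. So turning one spin up raises the penalty in (4) by at most $2\beta(1+\rho)h$. The tilt defining $\nu$ is increasing. Holley's inequality therefore gives $\nu\succeq\mu_{-\rho h}$.

Also $\mu^-\succeq\mu_{-\rho h}$. By left-continuity of the minus state in the field, $\delta_h:=-m-\mu_{-\rho h}(\sigma_0)\to0$. Gluing the two monotone couplings gives $\sigma\sim\nu$ and $\sigma'\sim\mu^-$ with
$$\mathbb E|\sigma_y-\sigma'_y|\le e_y:=\nu(\sigma_y)+m+2\delta_h .\tag{6}$$

*Step 2: typical boundary conditions.* For any cube $D$ of side $n$, put
$$\Delta_D(\xi,\xi')=\frac1a\sum_{x\in D,\,y\notin D}J_{xy}|\xi_y-\xi'_y|,\qquad \Theta(\xi)=\frac1a\log\mu_D^\xi\big(e^{aw(V_D)_+^\theta}\big)\ge0 .$$
The unnormalized weights of $\mu_D^\xi$ and $\mu_D^{\xi'}$ differ by a factor of at most $e^{\beta a\Delta_D}$. Hence $|\Theta(\xi)-\Theta(\xi')|\le2\beta\Delta_D$.

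We claim that $\mu^-(\Theta)\to0$. We may assume $0\in D$. For $K'\gg K$, Jensen's inequality and (2) give $\mu^-_{\Lambda_{K'}}(\Theta)\to0$.

Couple $\mu^-_{\Lambda_{K'}}\preceq\mu^-$ monotonically. Each site of $\Lambda_{K'/2}$ disagrees with probability $o(1)$. By (J), the mean of $\Delta_D$ in this coupling is at most $o(1)+CK^d(K')^{-s}$. Letting $K'\to\infty$ proves the claim.

Fix $\varepsilon\in(0,1)$. Call the pair $(\sigma,\sigma')$ *typical* if $\Theta(\sigma')\le\varepsilon$ and $V_{Q\setminus D}(\sigma)\ge-\varepsilon$ for every $Q\in\mathcal Q$ meeting $D$. This has probability $1-o(1)$. For the second condition, use Lemma 4: the conditional law of $\nu$ in $Q$ has density $e^{O(a)}$ with respect to $\mu_Q^\sigma$.

*Step 3: one cube.* Given $\sigma$ outside $D$, the law of the configuration $\omega$ in $D$ is proportional to $e^{a\Phi(\omega)}\mu_D^\sigma(\omega)$. Writing $p_Q=V_{Q\setminus D}(\sigma)$,
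$$\begin{aligned}\Phi={}&cV_D+\kappa'\big[\min(p_{Q_0}+V_{Q_0\cap D},v_c)-\min(p_{Q_0},v_c)\big]\\&-c(1+\rho)k^{-d}\sum_Q\big[(p_Q+V_{Q\cap D}-v_c)_+-(p_Q-v_c)_+\big]+o(1).\end{aligned}$$
The cube $D$ meets at most $(k+1)^d$ cubes $Q$, and is contained in at least $(k-1)^d$ of them. For $p,u\ge0$,
$$\min(p+u,v_c)-\min(p,v_c)\le\min(u,v_c),$$
$$(p+u-v_c)_+-(p-v_c)_+\ge(u-v_c)_+ .$$

By Lemma 4 we may discard those $\omega$ for which some $V_{D\cap Q}$ or $V_{D\setminus Q}$ is below $-\varepsilon$. For a typical pair and all remaining $\omega$, (3) gives
$$-C\big((V_D)_++\varepsilon\big)\le\Phi\le w(V_D)_+^\theta-\gamma V_D+C\varepsilon .$$

The upper bound and $\Theta(\sigma')\le\varepsilon$ give $\mu_D^{\sigma'}(e^{a(\Phi+\gamma V_D)})\le e^{C\varepsilon a}$. By Markov's inequality, $V_D\le(2\varepsilon/w)^{1/\theta}\le C\varepsilon$ with $\mu_D^{\sigma'}$-probability $1-o(1)$. So the lower bound gives $\mu_D^{\sigma'}(e^{a\Phi})\ge e^{-C\varepsilon a}$.

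Now apply Jensen's inequality, and change the boundary condition from $\sigma$ to $\sigma'$ while keeping the function $\Phi$ fixed:
$$\gamma\,\nu(V_D\mid\sigma_{D^c})\le\frac1a\log\frac{\mu_D^\sigma(e^{a(\Phi+\gamma V_D)})}{\mu_D^\sigma(e^{a\Phi})}\le2\beta\Delta_D(\sigma,\sigma')+C\varepsilon .$$
Atypical pairs contribute $o(1)$ to the mean, since $V_D$ is bounded. As $\varepsilon$ is arbitrary, uniformly in $D$,
$$L^{-d}\sum_{y\in D}e_y\le C\,\mathbb E\Delta_D(\sigma,\sigma')+o(1).\tag{7}$$

*Step 4: contraction.* Let $\Sigma=\sup_QL^{-d}\sum_{y\in Q}e_y$, which is finite. Fix $Q$, and take a uniformly shifted grid of mesh $n$. The cells meeting $Q$ lie in a fixed cube $Q^*$ of side $(k+2)n$. Every translate of $Q^*$ is covered by $3^d$ members of $\mathcal Q$.

The sites $x$ and $x+z$ lie in different cells with probability at most $C\min(|z|/n,1)$. Sum (7) over the cells meeting $Q$, average over the shift, and take the supremum over $Q$. By (6) and (J),
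$$\Sigma\le\frac Ca\sum_zJ(z)\min(|z|/n,1)\,L^d\Sigma+o(1)\le CK^{-s}\Sigma+o(1).$$
Choose $K$ with $CK^{-s}\le1/2$. Then $\Sigma=o(1)$, which proves (5). ∎

### 3.2 Proof of part 1

Let $\zeta_u$ be the Glauber dynamics for the energy (4), started from $\pi$. It is stationary and reversible [17, Ch. IV]. Couple it with the true process so that $\sigma_0\le\zeta_0$.

Let $\mathcal B_Q=\{V_Q\ge v_c-1/(mL^d)\}$ and $N=L^3t$. Let $\mathsf T$ be the first time that $\zeta_u\in\mathcal B_Q$ for some $Q$ meeting $[-N,N]^d$. All rates are at most $1$, so reversibility and Proposition 5 give
$$\mathbb P(\mathsf T\le t)\le CN^d\big(1+t(kn)^d\big)\sup_Q\pi(\mathcal B_Q)\le e^{a((d+1)\alpha-\kappa v_c+o(1))}\to0 .$$

Before time $\mathsf T$, the process $\zeta$ follows the rates of $\bar H$ in $[-N,N]^d$. At a site $x$ there, a discrepancy $\sigma(x)>\zeta(x)$ is created at rate at most $C\sum_y\bar J_{xy}\mathbf 1_{\sigma(y)>\zeta(y)}$. Hence $p_x(u)=\mathbb P(\sigma_u(x)>\zeta_u(x),\,\mathsf T>u)$ satisfies
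$$p_x(u)\le C\int_0^u\sum_y\bar J_{xy}\,p_y(u')\,du' .$$
The range of $\bar J$ is at most $L^2$. For $|x|\le N/2$ we can thus iterate $j=\lfloor Lt/2\rfloor$ times, and get $p_x(t)\le(Ct)^j/j!\to0$.

Average over a cube $Q$ containing the origin. By translation invariance and Proposition 5, $\mathbb E\sigma_t(0)\le-m+o(1)$. This is the first half of (1). ∎

## 4. Relaxation near a droplet profile

Let $A\subset\Lambda_{2K}$ be a centred box, and let $\Omega_A$ be the set of configurations equal to $-1$ outside $A$. We consider the measures
$$\mu\ \propto\ \exp\big(a(cV_{A\cap B_{v'}}+bV_{B_v})\big)\,\mu_A^-,\qquad 0\le v\le v',\quad b\ge0,\quad B_v\subset A,\tag{8}$$
with $v'$ and $b$ in bounded ranges. These are Ising measures with field $h$ on $B_{v'}$ and an additional field $bh/c$ on $B_v$.

Let $P_t$ and $\mathcal E$ be the corresponding Glauber semigroup and Dirichlet form. Let $\operatorname{dist}$ be Hamming distance. The statements of this section hold for large $L$, uniformly over the measures (8).

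The first lemma says that, on the scale $e^a$, flipping a small positive fraction of the spins is almost free.

**Lemma 6.** *For each $\varepsilon>0$ there is $\eta(\varepsilon)>0$, independent of $K,v,v',b$, with the following property. For every $g:\Omega_A\to\mathbb R$ there is $G\ge0$ such that $\mu(G^2)\le e^{\varepsilon a}\mathcal E(g)$ and*
$$|g(\sigma)-g(\sigma')|\le G(\sigma)+G(\sigma')\quad\text{whenever }\operatorname{dist}(\sigma,\sigma')\le3\eta(\varepsilon) L^d .$$

*Proof.* Let $r=\lceil\delta L\rceil$. Each of the $r^d$ shifts $u$ of the grid of mesh $r$ cuts $A$ into a bounded number of cells $D_1,D_2,\dots$.

We recall the canonical path bound in a cell $D$ (see [19, 23]). Order its sites lexicographically. For each $z$, an initial segment separates at most $C\min(|z|r^{d-1},r^d)$ pairs $(x,x+z)$ of the cell. By (J), the total coupling across the cut is at most $Cr^{d-s}$.

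Exchanging an initial segment between two independent samples therefore changes their joint weight by a factor of at most $e^{Cr^{d-s}}$. Pass from one sample to the other one site at a time and use Cauchy–Schwarz. This gives
$$\mu\big(\operatorname{Var}_\mu(g\mid\sigma_{D^c})\big)\le e^{Cr^{d-s}}\mathcal E(g).\tag{9}$$

Let $\mathcal K_u$ be the kernel that resamples $D_1,D_2,\dots$ in turn from their conditional laws:
$$\mathcal K_u(\sigma,\omega)=\prod_i\mu\big(\omega_{D_i}\mid\omega_{D_j}\ (j<i),\ \sigma_{D_j}\ (j>i)\big).\tag{10}$$
Put $G_u(\sigma)^2=\sum_\omega\mathcal K_u(\sigma,\omega)(g(\sigma)-g(\omega))^2$. Each resampling preserves $\mu$. So (9) and Cauchy–Schwarz give $\mu(G_u^2)\le e^{C\delta^{d-s}a}\mathcal E(g)$.

Suppose that $\sigma$ and $\sigma'$ differ on a set $S$ with $|S|\le3\eta L^d$. By (10),
$$\mathcal K_u(\sigma,\cdot)\le e^{4\beta I_u}\mathcal K_u(\sigma',\cdot),\qquad I_u=\sum_{y\in S}\ \sum_{x\notin\text{cell}(y)}J_{xy}.$$
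By (J), the average of $I_u$ over $u$ is at most $C\eta\delta^{-s}a$. For a shift with $I_u$ at most this average,
$$\begin{aligned}|g(\sigma)-g(\sigma')|&\le\sum_\omega\mathcal K_u(\sigma,\omega)\big(|g(\sigma)-g(\omega)|+|g(\omega)-g(\sigma')|\big)\\&\le G_u(\sigma)+e^{C\eta\delta^{-s}a}G_u(\sigma').\end{aligned}$$
Take $G=e^{C\eta\delta^{-s}a}\max_uG_u$. The constants $C$ depend only on $\beta$ and $J$. Choose $\delta$ small, and then $\eta$ small. ∎

The configurations that look like the droplet $B_v$ form the set
$$\mathcal A_v(\eta)=\{v+V_A-2V_{B_v}\le\eta\}.$$

**Lemma 7.** *Fix $C_0$. If $S,S'\subset\mathcal A_v(\eta)$ both have $\mu_A^-$-measure at least $e^{-C_0a}$, then $\operatorname{dist}(S,S')\le3\eta L^d$.*

*Proof.* We use Marton's coupling [20]. Let $\chi=+1$ on $B_v$ and $\chi=-1$ elsewhere. Tile all but $o(L^d)$ sites of $A$ by $\ell$-cubes $R$ on which $\chi$ is constant. Let $\zeta$ have the independent laws $\mu_R^{\chi}$ in these cubes, and equal $-1$ elsewhere.

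Reveal $\sigma\sim\mu_A^-(\cdot\mid S)$ one cube at a time. Its relative entropy with respect to $\mu_A^-$ is at most $C_0a$. By the chain rule and Pinsker's inequality, the expected total variation distances between the successive conditional laws of the two measures sum to at most $\sqrt{C_0a|A|}=o(L^d)$.

Under $\mu_A^-$, each conditional law lies between $\mu_R^-$ and $\mu_R^+$. We can therefore couple $\sigma$ with $\zeta$ so that $\chi_x(\zeta_x-\sigma_x)\ge0$ outside a set of expected size $o(L^d)$.

On $\mathcal A_v(\eta)$ we have $\sum_{x\in A}(m-\chi_x\sigma_x)\le2m\eta L^d+o(L^d)$. Thus
$$2\,\mathbb E\operatorname{dist}(\sigma,\zeta)\le2m\eta L^d+\varepsilon_\ell|A|+o(L^d).$$
Do the same for $S'$, glue the two couplings along $\zeta$, and take $\ell$ large. ∎

For $\mathcal S\subset\Omega_A$, let $\partial\mathcal S$ be the set of configurations in $\mathcal S$ from which one flip in $A$ leaves $\mathcal S$.

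**Lemma 8.** *Fix $\varepsilon\in(0,1)$, $\eta\le\eta(\varepsilon)$ and $\gamma,C_0>0$. Suppose that $\pi=\mu(\cdot\mid\mathcal S)$ satisfies*
$$\mu(\mathcal S)\ge e^{-C_0a},\qquad \pi(\mathcal A_v(\eta)^c)\le e^{-\gamma a},\qquad \pi(\partial\mathcal S)\le e^{-3\varepsilon a}.$$
*Then for $T=e^{2\varepsilon a}$ and all $0\le f\le1$,*
$$\pi\big(|P_Tf-\pi(f)|\big)\le e^{-a\min(\gamma,\varepsilon)/4}.$$

*Proof.* Let $g(\sigma)=\mathbb E_\sigma[f(\sigma_T);\ \sigma_u\in\mathcal S\text{ for all }u\le T]$. Starting from $\pi$, the probability of leaving $\mathcal S$ by time $T$ is at most $T|A|\pi(\partial\mathcal S)\le|A|e^{-\varepsilon a}$. This bounds $\pi(|P_Tf-g|)$. By reversibility it also bounds $|\pi(g)-\pi(f)|$.

The spectral theorem for the killed process gives $\mathcal E(g)\le\mu(\mathcal S)/T$. So the function $G$ of Lemma 6 has $\pi(G^2)\le e^{-\varepsilon a}$. The set $\mathcal U=\mathcal A_v(\eta)\cap\{G\le e^{-\varepsilon a/3}\}$ then has $\pi(\mathcal U^c)\le e^{-\gamma a}+e^{-\varepsilon a/3}$.

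Let $q_-\le q_+$ be quantiles of $g$ under $\pi(\cdot\mid\mathcal U)$ at levels $e^{-a}$ and $1-e^{-a}$. The sets $\mathcal U\cap\{g\le q_-\}$ and $\mathcal U\cap\{g\ge q_+\}$ have $\mu_A^-$-measure at least $e^{-O(a)}$. By Lemma 7 they contain two points at distance at most $3\eta L^d$.

Lemma 6 now gives $q_+-q_-\le2e^{-\varepsilon a/3}$. Hence $\pi(|g-\pi(g)|)\le C(e^{-\gamma a}+e^{-\varepsilon a/3})$. ∎

## 5. Nucleation and growth

### 5.1 Three families of measures

Write $F_v(Z)=wZ^\theta-c\min(Z,v)$. The function $F_{v_c}$ increases strictly to infinity.

Fix $\varepsilon\in(0,1)$ with $(d+1)(\alpha-3\varepsilon)>\Gamma$. Choose constants in the following order.

- Let $\eta=\eta(\varepsilon)$. Take $\bar b$ with $\bar b\min(\eta/4,v_c)\ge\Gamma+1$.
- Let $2\gamma_1=\inf\{F_{v_c}(Z)-F_{v_c}(v):0\le v\le2v_c,\ Z\ge v+\eta/2\}$, which is positive.
- Take $v_1\in(v_c,2v_c)$ with $F(v_1)>0$ and $c(v_1-v_c)\le\gamma_1$.
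- Let $\varepsilon'=\min(\varepsilon,(\Gamma-F(v_1))/4)$ and $\eta'=\min(\eta(\varepsilon'),\varepsilon)$.
- Take $v_2$ with $F(v_2)<0$, and $v_3$ with $v_3^{1/d}W\supset v_2^{1/d}W+[-1,1]^d$.

The constant $K$ is chosen last. Put $\mathcal S=\{V_{\Lambda_K}\ge v_c\}$. With $\mu$ as in (8), consider these measures $\pi$:

| Family | Domain | Parameters | $\pi$ |
|---|---|---|---|
| (a) | $A\subset\Lambda_K$ | $v=0,\ v'=v_1,\ b=\bar b$ | $\mu$ |
| (b) | $A=\Lambda_K$ | $0\le v\le v'=v_1,\ b=\bar b$ | $\mu$ |
| (c) | $\Lambda_K\subset A\subset\Lambda_{2K}$ | $v_1\le v=v'\le v_3,\ 0\le b\le\bar b$ | $\mu$ conditioned on $\mathcal S$ |

Let $\mu_i$ be the measure (8) with $v=v'=v_i$ and $b=0$. Its domain is $\Lambda_K$ for $i=1,2$, and $\Lambda_{2K}$ for $i=3$.

**Lemma 9.** *For $K$ large there is $\gamma>0$ such that the following holds for large $L$. Each $\pi$ in (a)–(c) has a time $T\le e^{2\varepsilon a}$ with*
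$$\pi\big(|P_Tf-\pi(f)|\big)\le e^{-\gamma a}\qquad\text{for all }0\le f\le1.\tag{11}$$
*In (c), $\mu(\mathcal S^c)\le e^{-\gamma a}$ when $(v,b)$ is $(v_1,\bar b)$, $(v_2,0)$ or $(v_3,0)$. Finally, $\mu_1(\mathcal S)\ge e^{-\Gamma a}$.*

*Proof.* The measure $\mu$ is proportional to
$$M=e^{a(F(v)-bv)}\,e^{a(cV_{A\cap B_{v'}}+bV_{B_v})}\,\mu_A^- .$$
Put $X=V_{B_v}$ and $Z=V_A$. By Lemma 4, outside a negligible event and up to arbitrarily small errors,
$$0\le X\le v,\qquad X\le V_{A\cap B_{v'}}\le\min(Z,X+v'-v).$$
In (c) we likewise have $X\le V_{\Lambda_K}\le Z$.

*Lower bounds.* Apply (W2) to a fine finite net of values of $v$, and use monotonicity in $A$. For any $\tau>0$ and large $K$, we obtain
$$M(\Omega_A)\ge e^{-\tau a}\ \text{ in (a) and (b)},\qquad M(\mathcal S)\ge e^{-\tau a}\ \text{ in (c)}.\tag{12}$$
Case (a) needs only Lemma 4.

*Upper bounds.* Cut the bounded range of $(X,Z)$ into small cells and apply (W1). The $M$-mass of any closed set of values is at most $e^{-a(\inf I-o(1))}$, where
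$$I=wZ^\theta-c\min(Z,X+v'-v)-F(v)+b(v-X),\qquad 0\le X\le\min(v,Z).$$
By continuity and compactness, the bounds below are uniform in the parameters.

In (a) and (b),
$$I\ge F_{v_1}(Z)-F(v)+\bar b(v-X),\qquad F_{v_1}\ge0.$$
Suppose $v+Z-2X\ge\eta$. If $v-X\ge\eta/4$, then $I\ge1$. Otherwise $Z\ge v+\eta/2$, and
$$I\ge F_{v_c}(Z)-\gamma_1-F_{v_c}(v)\ge\gamma_1 .$$

In (c), $I=wZ^\theta-cX-F(v)+b(v-X)$. There are three regions to consider.

- On $\mathcal S$ we have $Z\ge v_c$ and $I\ge[F_v(Z)-F(v)]+c[\min(Z,v)-X]$. Both brackets are nonnegative. They vanish together only at $X=Z=v$, and the first tends to infinity with $Z$. So $I\ge\gamma_2>0$ when $v+Z-2X\ge\eta'$.
- On $\partial\mathcal S$ we have $X\le v_c\le Z$. So $I\ge\Gamma-F(v)\ge4\varepsilon'$.
- On $\mathcal S^c$ we have $X\le v_c$. By concavity, $I\ge F(X)-F(v)+b(v-X)\ge\min(bv-F(v),4\varepsilon')$. This is positive for the three listed pairs $(v,b)$.

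None of these lower bounds on $I$ depends on $K$. Take $\tau$ smaller than all of them and than $\varepsilon'$, and then fix $K$ so that (12) holds.

Lemma 8 now applies, with $(\varepsilon,\eta)$ and no conditioning in (a) and (b), and with $(\varepsilon',\eta')$ in (c). This gives (11). The third region gives the bounds on $\mu(\mathcal S^c)$.

For $\mu_1$ we have $I\ge-F(v_1)$ everywhere. So $\mu_1(\mathcal S)\ge e^{-a(F(v_1)+\tau+o(1))}\ge e^{-\Gamma a}$. ∎

### 5.2 Moving the droplet

We combine the estimates (11) by annealing; compare [15]. A *chain* is a sequence $\pi_0,\dots,\pi_n$ of measures from (a)–(c), with $n=O(L^d)$, in which each step does one of the following:

- adds a site to $A$;
- changes $b$ or $v$ by at most $1/L$, with $v'=v$ in (c);
- drops the conditioning on $\mathcal S$ at $A=\Lambda_K$, $(v,b)=(v_1,\bar b)$.

In each case $\pi_{i-1}\le e^{o(a)}\pi_i$.

Let $P^{(i)}$ be the kernel in (11) for $\pi_i$, and let $\mathbf P=P^{(0)}\cdots P^{(n)}$. For $0\le f\le1$, put $f_i=P^{(i)}\cdots P^{(n)}f$ and $f_{n+1}=f$. By (11),
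$$|\pi_{i-1}(f_i)-\pi_i(f_{i+1})|\le e^{-(\gamma-o(1))a}.$$
Summing over $i$, and using (11) once more for $\pi_0$, gives
$$\pi_0\big(|\mathbf Pf-\pi_n(f)|\big)\le e^{-\gamma a/2}.\tag{13}$$

The kernel $\mathbf P$ is a Glauber dynamics with time-dependent domain and field, so it preserves monotonicity. If the additional field is absent throughout the chain, this dynamics stays below the true process.

Call an event $\mathcal G$ *likely* if it is increasing, depends only on the spins in $\Lambda_K$, and has $\mu_2(\mathcal G)\ge1-1/L$. For $i\in\mathbb Z^d$, let $\mathcal G[i]$ be its translate by $\lfloor L\rfloor i$.

**Proposition 10.** *There are times $T_1,T_2\le e^{3\varepsilon a}$ such that, for every likely $\mathcal G$, the true process has these two properties.*

- **Nucleation.** *There is an event of probability at least $e^{-\Gamma a}/8$, determined by the clocks and marks in $\Lambda_K\times[0,T_1]$, on which $\sigma_{T_1}\in\mathcal G$ for every $\sigma_0$.*
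- **Growth.** *There is a likely event $\mathcal G^*$ with the following property. For each $\sigma_0\in\mathcal G^*$ there is an event of probability at least $1-(3^d+1)/L$, determined by the clocks and marks in $\Lambda_{2K}\times[0,T_2]$, on which $\sigma_{T_2}\in\bigcap_{\|i\|_\infty\le1}\mathcal G[i]$.*

*Proof of growth.* Take the chain in (c), with $b=0$, that raises $v$ from $v_2$ to $v_3$ and then enlarges $A$ from $\Lambda_K$ to $\Lambda_{2K}$. By (13) and Lemma 9, $\mu_2(|\mathbf Pf-\mu_3(f)|)\le L^{-2}$.

Let $f$ be the indicator of $\bigcap_{\|i\|_\infty\le1}\mathcal G[i]$. The measure $\mu_3$ dominates each of the corresponding translates of $\mu_2$, so $\mu_3(f)\ge1-3^d/L$. By Markov's inequality, the event
$$\mathcal G^*=\{\sigma\in\Omega_{\Lambda_K}:\mathbf Pf(\sigma)\ge1-(3^d+1)/L\}$$
is likely. The true process dominates the dynamics $\mathbf P$ started from the restriction of $\sigma_0$ to $\Lambda_K$.

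*Proof of nucleation.* Let $\hat\mu_1=\mu_1(\cdot\mid\mathcal S)$. We construct three stages, in reverse order.

For the last stage, take the chain in (c), with $b=0$ and $A=\Lambda_K$, from $v_1$ to $v_2$. By (13), the increasing event $\mathcal G'=\{\mathbf P\mathbf 1_{\mathcal G}\ge1/2\}$ has $\hat\mu_1(\mathcal G')=1-o(1)$.

The middle stage is the time reversal of a shrinking droplet. Take the chain that starts at $\hat\mu_1$, raises $b$ to $\bar b$, drops the conditioning, and lowers $v$ to $0$ in (b). It ends at $\mu_1$. Let $u$ be its duration, and let $P_u$ be the Glauber kernel of $\mu_1$.

All fields in this chain are at least those of $\mu_1$. So $P_u\mathbf 1_{\mathcal D}\ge\mathbf P\mathbf 1_{\mathcal D}$ for every decreasing event $\mathcal D$. Take
$$\mathcal D=\{P_u\mathbf 1_{\mathcal G'}<\mu_1(\mathcal S)/2\}.$$
By reversibility and (13),
$$\tfrac12\mu_1(\mathcal S)\mu_1(\mathcal D)\ge\mu_1(\mathbf 1_{\mathcal D}P_u\mathbf 1_{\mathcal G'})=\mu_1(\mathbf 1_{\mathcal G'}P_u\mathbf 1_{\mathcal D})\ge\mu_1(\mathcal S)\big(\mu_1(\mathcal D)-o(1)\big).$$
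Hence $\mu_1(\mathcal D)=o(1)$.

For the first stage, take the chain in (a) from $A=\emptyset$ to $A=\Lambda_K$. It starts at the all-minus configuration. By (13), it ends outside $\mathcal D$ with probability at least $1/2$.

Now run the first stage, then $P_u$, then the last stage. This process stays below the true one. It ends in $\mathcal G$ with probability at least $\frac12\cdot\frac12e^{-\Gamma a}\cdot\frac12$. ∎

### 5.3 Proof of part 2

The event $\mathcal G_0=\{V_{B_{v_2}}\ge v_2-2\varepsilon\}$ is likely. Indeed, the proof of Lemma 9 shows that $\mu_2$ concentrates on $\mathcal A_{v_2}(\eta')$ with exponentially small error, and $\eta'\le\varepsilon$.

Define $\mathcal G_{k+1}=\mathcal G_k^*$. Put $t_k=t-kT_2$ and $N=\lfloor t/(2T_2)\rfloor$. Call $(i,k)$ *good* if $\sigma_{t_k}\in\mathcal G_k[i]$.

Consider the points $(i,k)$ with $N/2\le k\le N$, $\|i\|_1\le N/4$ and $\|i\|_1+k$ even. The nucleation event for such a point uses the region $(\Lambda_K+\lfloor L\rfloor i)\times(t_k-T_1,t_k]$. We can select at least $c_0(te^{-3\varepsilon a})^{d+1}$ points whose regions are disjoint.

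Since $(d+1)(\alpha-3\varepsilon)>\Gamma$, one of them is good with probability $1-o(1)$. Stop at the first time $t_k$ at which this happens, and pick such a point $(i,k)$.

Call $(j,l+1)$ *open* if it is not good, or if the translated growth event for $\mathcal G_l$ occurs during $(t_{l+1},t_l]$. If $(j,l+1)$ is good and open, then $(j',l)$ is good whenever $\|j'-j\|_\infty\le1$.

Given the past at time $t_{l+1}$, the indicators of openness in this layer have a range of dependence bounded in terms of $K$. Each has mean $1-O(1/L)$. Apply the domination theorem of [18] one layer at a time. After the stopping time, the open points dominate independent site percolation with parameter $p_L\to1$.

Restrict to a doubly infinite self-avoiding lattice path that passes through $i$ and $0$ and joins them in $\|i\|_1\le k/2$ steps. This gives oriented percolation in $1+1$ dimensions.

In that model, the probability of an open path with displacement $(j,k)$ tends to $1$ as $p\to1$, uniformly over $k$ and $|j|\le k/2$ with $j+k$ even. This follows from the contour estimates in [10]: with probability close to $1$, the cluster of the source extends past $\pm k/2$ at level $k$, and the target is connected back to the initial level. By planarity these paths meet.

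Therefore $(0,0)$ is good with probability $1-o(1)$. Average over $B_{v_2}$ and use translation invariance:
$$\mathbb E_-\sigma_t(0)\ge m-4m\varepsilon/v_c-o(1).$$
Since $\varepsilon$ can be arbitrarily small, this is the second half of (1). Theorem 2 is proved. ∎

## 6. Long-range droplets: proof of Theorem 3

We use two known results.

- **Raoufi [21].** For summable, irreducible, translation-invariant ferromagnetic couplings on $\mathbb Z^d$, every translation-invariant zero-field Gibbs state is a mixture of $\mu^+$ and $\mu^-$. The spontaneous magnetization is continuous at every $\beta>\beta_c$.
- **Volume-order large deviations [13, Ch. 15].** For absolutely summable interactions, the empirical field in a cube, with any boundary condition, satisfies a large deviation principle at speed equal to the volume. The rate vanishes exactly on the translation-invariant Gibbs states.

In Sections 6.1 and 6.2, $\Lambda=\Lambda_K$ is fixed and constants may depend on $K$. Throughout Section 6, $\mu=\mu^-_{\Lambda_K}$.

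Let $q=d+s$ for (ISO), and $q=1+s$ for (AX). Define the slowly varying part of the interaction, and its discrete nonlocal perimeter, by
$$J^\delta=\min\big(J,(\delta L)^{-q}\big),\qquad p_\delta(E)=\frac1a\sum_{x\in E,\,y\notin E}J^\delta_{xy}.$$
We have $\sum_zJ^\delta(z)\le C(\delta L)^{-s}$.

### 6.1 Geometry

For bounded measurable $E\subset\mathbb R^d$,
$$\operatorname{Per}(E)\ge\operatorname{Per}(W)|E|^\theta.\tag{14}$$
For (ISO), this is the fractional isoperimetric inequality [12].

For (AX), let $l_i(x)$ be the length of the section of $E$ through $x$ in direction $i$. The one-dimensional inequality gives
$$\operatorname{Per}(E)\ge\frac2{s(1-s)}\int_E\sum_il_i(x)^{-s}dx .$$
Let $U$ be uniform on $E$, and let $\mathsf h$ denote differential entropy. Han's inequality [14] gives
$$\sum_i\mathbb E\log l_i(U)=\sum_i\mathsf h(U_i\mid U_j,\,j\ne i)\le\mathsf h(U)=\log|E| .$$
By Jensen's inequality, $\operatorname{Per}(E)\ge\frac{2d}{s(1-s)}|E|^{1-s/d}$. This is (14), with equality for cubes.

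**Lemma 11.**

1. *Every $E\subset\Lambda$ differs in at most $C\delta^sp_\delta(E)L^d$ sites from a union of cells of the grid of mesh $r=\lceil\delta L\rceil$.*
2. *For every $v>0$,*
$$\liminf_{\delta\to0}\ \liminf_{L\to\infty}\ \inf\{p_\delta(E):E\subset\Lambda,\ |E|\ge vL^d\}\ge\operatorname{Per}(W)v^\theta .$$

*Proof.* (1) Suppose that $E$ has density $f$ in a cell. The pairs within that cell contribute at least $c_0r^{d-s}f(1-f)$ to $a\,p_\delta(E)$.

For (ISO), this holds because each of the $r^{2d}f(1-f)$ separated pairs has weight at least $c_0r^{-d-s}$. For (AX), the Efron–Stein inequality shows that at least $r^{d+1}f(1-f)$ separated pairs lie on axis-parallel lines. Each has weight at least $c_0r^{-1-s}$. Now round $f$ to $0$ or $1$ in each cell.

(2) If the claim fails, there are $\delta_n\to0$, $L_n\to\infty$ and sets $E_n$ with $|E_n|\ge vL_n^d$ and $p_{\delta_n}(E_n)\le p<\operatorname{Per}(W)v^\theta$. For each fixed $\delta$, eventually $p_\delta(E_n)\le p$.

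By (1), the rescaled sets $L_n^{-1}(E_n+[0,1)^d)$ are precompact in $L^1$. A subsequential limit $E$ has $|E|\ge v$. For fixed $\delta$, the Riemann sums $p_\delta(E_n)$ converge to the perimeter of $E$ for the kernel capped at $\delta^{-q}$. Letting $\delta\to0$ gives $\operatorname{Per}(E)\le p$, which contradicts (14). ∎

### 6.2 Proof of (W1)

*Step 1: replacing spins by a set.* For odd $\ell$, put
$$u_i(x)=\frac1\ell\sum_{j=0}^{\ell-1}\sigma_{x+je_i},\qquad \chi_x=\operatorname{sign}u_1(x),\qquad E=\{x\in\Lambda:\chi_x=1\}.$$
The states $\mu^\pm$ are mixing, so $\mu^\pm(\sum_i|u_i(0)-m\chi_0|)\to0$ as $\ell\to\infty$.

Apply the two quoted results, and let $\ell\to\infty$ slowly with $L$. We obtain an event $\mathcal R$ with $a^{-1}\log\mu(\mathcal R^c)\to-\infty$, on which
$$\sum_{x\in\Lambda}\sum_i|u_i(x)-m\chi_x|=o(L^d).$$
In particular, on $\mathcal R$ we have $V_D=|E\cap D|L^{-d}+o(1)$ for all cubes $D\subset\Lambda$.

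With $\sigma=-1$ outside $\Lambda$, define
$$Y_\delta=\frac1a\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J^\delta_{xy}\sigma_x\sigma_y,\qquad y_\delta=\frac{m^2}a\sum_{\{x,y\}\subset\Lambda}J^\delta_{xy}+\frac ma\sum_{x\in\Lambda,\,y\notin\Lambda}J^\delta_{xy}.$$
Both are at most $C\delta^{-s}$ in absolute value.

For (ISO), shifting $J^\delta$ by $e_1$ changes it by $O((\delta L)^{-1-s})$ in $\ell^1$ norm. For (AX), the same holds for the part of $J^\delta$ on the $i$-th axis, shifted by $e_i$.

So on $\mathcal R$ we may replace $\sigma$ inside $\Lambda$ first by the appropriate $u_i$, and then by $m\chi$. This changes $Y_\delta$ by $o(1)$. Since $m\ge m^2$, we obtain on $\mathcal R$
$$y_\delta-C\delta^{-s}|E|L^{-d}-o(1)\le Y_\delta\le y_\delta-2m^2p_\delta(E)+o(1).\tag{15}$$

*Step 2: the two phases do not mix finely.* For small $t>0$, let $m_t$ be the spontaneous magnetization at inverse temperature $(1-t)\beta$.

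For $t'\le t$ we have $J-t'J^\delta\ge(1-t)J$. By Griffiths' inequalities, the mean of $Y_\delta$ under the couplings $J-t'J^\delta$, with minus boundary condition, is at least $(m_t/m)^2y_\delta$. Integrating the derivative of the log partition function over $t'\in[0,t]$ gives
$$\mu\big(e^{-t\beta aY_\delta}\big)\le\exp\big(-t\beta a(m_t/m)^2y_\delta\big).$$

Given $\varepsilon>0$, use continuity of the magnetization to fix $t$ with $(1-m_t^2/m^2)\,\delta^sy_\delta\le m^2\varepsilon$. This choice is independent of $\delta$. Markov's inequality and (15) give, for large $L$,
$$\mu\big(\mathcal R,\ \delta^sp_\delta(E)\ge\varepsilon\big)\le\exp(-c_\varepsilon\delta^{-s}a),\tag{16}$$
with $c_\varepsilon>0$ independent of $\delta$.

*Step 3: removing the slowly varying part.* Fix $\delta$. Let $\tilde\mu$ be the measure in $\Lambda$ with minus boundary condition and the ferromagnetic couplings $J-J^\delta$. Then $\mu\propto e^{\beta aY_\delta}\tilde\mu$. We claim that
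$$\tilde\mu\big(e^{\beta aY_\delta}\big)\ge e^{\beta a(y_\delta-o(1))}.\tag{17}$$

We have $\tilde\mu\le e^{C\delta^{-s}a}\mu$. Given $\varepsilon$, apply (16) at a much smaller scale $\delta'\le\varepsilon$. With $\tilde\mu$-probability $1-o(1)$, both $\mathcal R$ and $(\delta')^sp_{\delta'}(E)\le\varepsilon$ hold.

Let $\bar\sigma_D$ be the mean spin in a cell $D\subset\Lambda$ of the grid of mesh $\lceil\delta'L\rceil$. By Lemma 11(1),
$$\sum_D|D|\,\tilde\mu\big((m-|\bar\sigma_D|)_+\big)\le C\varepsilon L^d .$$
So all but $C\sqrt\varepsilon L^d$ sites of $\Lambda$ lie in cells with $\tilde\mu(|\bar\sigma_D|\ge m-\sqrt\varepsilon)\ge1/2$.

The measure $\tilde\mu$ is stochastically below its spin flip. Hence each such cell has $\tilde\mu(\bar\sigma_D\le-m+\sqrt\varepsilon)\ge1/4$. The number of cells is bounded as $L\to\infty$, so the FKG inequality gives
$$\liminf_{L\to\infty}\tilde\mu\big(\mathcal R,\ V_\Lambda\le C\sqrt\varepsilon\big)>0 .$$
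The lower bound in (15) now proves (17), since $\varepsilon$ is arbitrary.

*Step 4: conclusion.* Let $0<v'<v$. By (17) and the upper bound in (15),
$$\mu(\mathcal R,\ V_\Lambda\ge v)\le\exp\Big(-2\beta m^2a\inf_{|E|\ge v'L^d}p_\delta(E)+o(a)\Big).$$
Let $L\to\infty$, then $\delta\to0$, and then $v'\uparrow v$. Lemma 11(2) gives (W1). ∎

### 6.3 Proof of (W2)

Take $K$ large, with $B_v\subset\Lambda_{K/4}$. In the monotone coupling of $\mu$ and $\mu^-$, each site of $\Lambda_{K/2}$ disagrees with probability $o(1)$. Since $\mu^-$ is mixing, $V_{B_v}\to0$ in $\mu$-probability. For the same reason, $\mu(\sigma_x\sigma_y)\to m^2$ uniformly over $x,y\in\Lambda_{K/2}$ with $|x-y|\ge\sqrt L$.

Let $\nu$ be the image of $\mu$ under flipping all spins in $B_v$. Then $\mathcal C=\{V_{B_v}\ge v-\tau\}$ has $\nu(\mathcal C)\to1$. The relative entropy is
$$\operatorname{Ent}(\nu\mid\mu)=2\beta\sum_{x\in B_v,\,y\notin B_v}J_{xy}\,\mu(\sigma_x\sigma_y).$$

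Pairs with $|x-y|<\sqrt L$ contribute $o(a)$, because $s<1$ and $|B_v\setminus(B_v+z)|\le C|z|L^{d-1}$. Pairs with $y\notin\Lambda_{K/2}$ contribute at most $CvK^{-s}a$, with $C$ independent of $K$. The remaining pairs form a Riemann sum, and contribute at most $(2\beta m^2\operatorname{Per}(W)v^\theta+o(1))a$.

Thus $\operatorname{Ent}(\nu\mid\mu)\le(wv^\theta+CvK^{-s}+o(1))a$. The standard entropy inequality [22]
$$\log\mu(\mathcal C)\ge-\frac{\operatorname{Ent}(\nu\mid\mu)+\log2}{\nu(\mathcal C)}$$
gives (W2). This completes the proofs of Theorems 3 and 1. ∎
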